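# One tile suffices: aperiodic monotiles for Sturmian lattices of every computable slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akiyama, Hamada and Ito constructed, for each quadratic irrational $\alpha$, a finite aperiodic tile set that enforces Sturmian lattices of slope $\alpha$ up to Galois conjugacy. We show that a single tile without matching rules enforces exactly the slope $\alpha$, for every computable $\alpha$. No other slope can be enforced. The proof simulates an arbitrary set of Wang tiles by congruent copies of one disconnected polyomino. In particular, it is undecidable whether one tile tiles the Euclidean plane.

## 1. Introduction

As in [AHI], a tile is a compact set equal to the closure of its interior, and it need not be connected. Tilings use congruent copies, with reflections allowed. A *polyomino* is a finite union of squares of the unit grid, again not necessarily connected. Our tiles have no colours or matching rules.

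### Previous results

A *Sturmian lattice* is a triple of real sequences with $|a(i)+b(j)+c(k)|=1/2$ whenever $i+j+k=0$. The sequences give the positions of three families of parallel lines. When all gaps lie in some set $\{\kappa,\kappa+1\}$, the frequency of the wide gap is called the *slope*.

Akiyama, Hamada and Ito [AHI, Theorem 4] enforce each quadratic irrational slope, up to Galois conjugacy, by a finite aperiodic tile set. Their bound on the number of tiles grows linearly with the expansion constant [AHI, Theorem 5]. They ask for non-quadratic slopes, for a uniform bound on the number of tiles, and for new aperiodic monotiles.

The best related results known to us are the following.

* **Slopes.** Kari, Labbé and Mostert [KLM] construct aperiodic Wang tile sets for pairs of stripe densities in a quadratic field. With many tiles, computable slopes can be reached through the simulation theorem of [AS, DRS]; see also [FS].
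* **Number of tiles.** Arbitrary Wang tile sets can be simulated by five shapes [Ol], by three [DL1], and by two [St, MU]. Stade [St] also does this with one shape subject to additional edge-to-edge rules. One shape alone suffices in dimension three [DL2]. That paper, of October 2026, lists the planar one-tile problem as open, even for disconnected tiles. With translations only, the problem for one polyomino is decidable [Bh].
* **Monotiles.** The planar aperiodic monotiles of [ST] (disconnected) and [SMKG] (disks) each enforce one particular structure.

### New results

For a polyomino $T$, let $\Omega(T)$ be the space of tilings by $T$ in which every tile is a union of grid squares. It is a $\mathbb Z^2$-shift of finite type (SFT).

**Definition.** $T$ *enforces* a $\mathbb Z^2$-subshift $X$ if the following hold.

* **(E1)** Every tiling of $\mathbb R^2$ by $T$ is congruent to one in $\Omega(T)$.
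* **(E2)** There are a finite-index lattice $L\subset\mathbb Z^2$ and a closed $L$-invariant set $\Omega_0$ with $\Omega(T)=\bigsqcup_{d\in\mathbb Z^2/L}(\Omega_0+d)$.
* **(E3)** For some identification of $L$ with $\mathbb Z^2$, there is a continuous equivariant surjection $\Omega_0\to X$.

Thus every tiling carries a locally recognizable lattice. A fixed local rule writes a configuration of $X$ on that lattice, and every configuration of $X$ occurs.

Throughout, $K=\{\operatorname{diag}(\pm1,\pm1)\}$ and $s(x,y)=(y,x)$. The group $D=K\cup sK$ is the symmetry group of the square.

**Theorem 1.** *From any finite set $\mathcal W$ of Wang tiles one can compute a polyomino $T$ that enforces the space $X$ of valid $\mathcal W$-tilings. More precisely, $L$ is $D$-invariant, and there is a homeomorphism $\Omega_0\to X^D$ under which $\lambda\in L$ shifts the coordinate $g\in D$ by $g^{-1}\lambda$.*

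For $\Sigma\subset[0,1]$, let $\mathrm{SL}(\Sigma)$ be the set of Sturmian lattices with slope in $\Sigma$, coded on $\mathbb Z^2$ as in Section 5. The set $\Sigma$ is *effectively closed* if its complement is the union of a computably enumerable family of rational open intervals.

**Theorem 2.** *Some polyomino enforces $\mathrm{SL}(\Sigma)$ if and only if $\Sigma$ is effectively closed. In particular, for every computable irrational $\alpha\in(0,1)$ there is an aperiodic monotile that enforces exactly the Sturmian lattices of slope $\alpha$.*

This covers all algebraic irrational slopes, and also slopes such as $1/\pi$. It answers the three questions of [AHI] quoted above.

**Corollary 3.** *It is undecidable whether congruent copies of a given polyomino tile the plane. It is also undecidable whether they admit a doubly periodic tiling.*

Indeed, by Theorem 1, $T$ has a tiling, or a doubly periodic tiling, exactly when $\mathcal W$ has one. Both properties of $\mathcal W$ are undecidable [Be, GK].

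Section 6 shows that $T$ can be replaced by a connected polygonal tile, whose interior is still disconnected. Our tiles are very large and use reflections. We make no claim about topological disks, or about tilings without reflections.

### Method

Section 2 encodes $\mathcal W$ as the problem of tiling a periodic region by a two-point tile turning about prescribed pivots. Periodic circuits of this kind appear in [MU], and one-in-three tiling gadgets in [MR]. Section 3 merges several tiling equations into one tile, an idea of Greenfeld and Tao [GT], here implemented with holes and keys.

The main new step is Section 4. In [MU], a second tile fills the complement of the periodic region. Here the copies of one tile form two populations, with orientations in $K$ and in $sK$. Each population fixes the positions of the other and fills the complement of the other's region.

## 2. A two-point tile with prescribed pivots

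Put $\Delta=\{(x,y)\in\mathbb Z^2: x+y\text{ even}\}$ and $\Delta(u,v)=\operatorname{diag}(u,v)\Delta$. For odd $u,v$, reducing coordinates identifies $\Delta/\Delta(u,v)$ with $\mathbb Z/u\times\mathbb Z/v$.

Let $u,v$ be odd and coprime. A *pinned system of period $(u,v)$* consists of a finite set $P\subset\Delta$ and two $\Delta(u,v)$-invariant subsets of $\Delta$: the *pins* $\Pi$ and the *cells* $R$. A *solution* is a map $\sigma:\Pi\to K$ such that the sets $c+\sigma(c)P$, for $c\in\Pi$, partition $R$. The group $\mathbb Z^2$ acts on solutions through the basis $(u,v),(u,-v)$.

**Proposition 4.** *From $\mathcal W$ one can compute a pinned system whose solution space is conjugate to $X$. In it, $\Pi\ne\Delta$, and $P$ consists of two points of $(0,u/2)\times(0,v/2)$.*

The proof has four steps.

### Step 1. Gates

A *gate* has three *terminals* $x,y,z$. They are unknown functions $\mathbb Z^2\to\{0,1\}$ with $x+y+z=1$. Terminals $x,y$ have *kind* 1, and $z$ has kind 2. We use finitely many gates, with constraints of two forms:

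* *constants:* $\tau\equiv0$ or $\tau\equiv1$;
* *links:* $\tau(n)+\tau'(n+e_j)=1$ for all $n$, where $j\in\{1,2\}$ and $\tau,\tau'$ are terminals of the same kind.

For every $V\subset\mathcal W$, take a gate $(x_V,y_V,z_V)$ with $y_V\equiv0$, so that $x_V=1-z_V$. For each pair of disjoint sets $V,V'$, take a new gate $(x,y,z)$. Link $x_V$ to $x$, $x_{V'}$ to $y$, and $z_{V\cup V'}$ to $z$, all with $j=1$. This determines the new gate and imposes exactly
$$z_V+z_{V'}=z_{V\cup V'}.$$
Also impose $z_{\mathcal W}\equiv1$. Solutions now correspond bijectively to maps $w:\mathbb Z^2\to\mathcal W$, with $z_V(n)=1$ if and only if $w(n)\in V$.

For each colour and each $j$, let $V$ be the set of tiles with that colour on the side facing $e_j$. Let $V'$ be the set of tiles without it on the side facing $-e_j$. The links $z_V(n)+z_{V'}(n+e_j)=1$ say that $w\in X$.

We may assume $\tau\ne\tau'$ in every link. Otherwise take the $z$-terminals $\tau_1,\tau_2$ of two new gates with $y\equiv0$. Replace the link $(\tau,\tau)$ by the links $(\tau,\tau_1)$, $(\tau_2,\tau_1)$, $(\tau_2,\tau)$, with the same $j$.

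### Step 2. A pinned problem in $\mathbb Z^2\times\mathbb Z^2$

A point $(\xi,m)$ has *position* $\xi$ and *level* $m$. In this problem each pin $(\xi,m)$ chooses $e\in\{\pm e_1,\pm e_2\}$ and covers
$$(\xi+e,\,m+e)\quad\text{and}\quad(\xi+e,\,m-e). \tag{1}$$
So it points to a neighbouring position and lays there a domino centred at its own level. The pairs (1) must partition the cells. We now specify the pins and cells.

**The graph $\Theta$.** In the plane of levels, take vertices $(2i,0)$ and $(2i,2)$ for $|i|\le\ell$. Join horizontally consecutive vertices, and add three vertical *rungs* at abscissae $-2\ell,0,2\ell$. We name each edge by its midpoint.

Let $\mu$ be the middle rung, and let $C_1,C_2$ be the left and right cycles through it. Both are induced subgraphs. A perfect matching of $C_i$ or of $\Theta$ contains both or neither of the two edges of $C_i$ adjacent to $\mu$. Its *$i$-state* is 1 or 0 accordingly. The following facts are immediate.

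* A perfect matching is determined by its states. All values occur, except $(1,1)$ for $\Theta$.
* Each edge of $C_i$ other than $\mu$ is used in exactly one of the two $i$-states.
* The edge $\mu$ is used exactly when all states are 0.

Give each constraint on terminals of kind $i$ a *private* horizontal edge of $C_i$. Taking $\ell$ large, arrange that the abscissae of the private edges and the rungs are pairwise at least 5 apart.

**Stations.** Number the gates $1,\dots,r$, and put
$$k=20r+20,\qquad \lambda(n)=n_1(6k+2,\,2k)+n_2(2k,\,6k+2).$$
*Row $n$* is the segment $\lambda(n)+[0,k]\times\{0\}$ in the plane of positions. A *station* is a position equipped with one of the graphs $C_1,C_2,\Theta$. Gate number $i$ has five stations in each row $n$, at the following horizontal offsets from $\lambda(n)+(20i,0)$.

| offset | 0 | 2 | 4 | 10 | 12 |
|---|---|---|---|---|---|
| graph | $C_1$ | $\Theta$ | $C_2$ | $C_1$ | $C_1$ |
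| intended states | $1-x$ | $(x,z)$ | $1-z$ | $1-y$ | $y$ |

The terminals $x,y,z$ correspond to the pairs of stations $(0,2)$, $(10,12)$, $(2,4)$, respectively. Below, $\zeta$ denotes the position of the left station of a terminal.

**Trees.** A *tree on level $m$* is a finite subtree of the grid graph on the positions $m+2\mathbb Z^2$. For every row we take the following trees.

* **(a)** For each terminal of kind $i$, on the level of the outer rung of $C_i$: the edge from $\zeta+(0,1)$ to $\zeta+(2,1)$.
* **(b)** For each gate, two trees on level $\mu$, in coordinates relative to that gate. The first is the path with corners $(2,1),(2,3),(12,3),(12,1)$. The second is the path from $(0,-3)$ to $(10,-3)$, with vertical edges up to $(0,-1),(4,-1),(10,-1)$.
* **(c)** For each terminal of kind $i$, and each horizontal edge $m$ of $C_i$ that is not private to a constraint involving this terminal: the single vertex $\zeta+(1,0)$, on level $m$.
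* **(d)** For each constant constraint, a single vertex on its private level $m$. In the intended states, exactly one of the terminal's two stations uses $m$. The vertex is $\zeta+(-1,0)$ if this is the left station, and $\zeta+(3,0)$ otherwise.
* **(e)** For each link, two paths on its private level. Let $\zeta$ belong to $\tau$ in row $n$, and $\zeta'$ to $\tau'$ in row $n+e_j$. One path joins $\zeta+(-1,0)$ to $\zeta'+(-1,0)$, and the other joins $\zeta+(3,0)$ to $\zeta'+(3,0)$. Each goes up, then right, then up. Their horizontal parts lie 2 and 4 units below row $n+e_j$, respectively, so the paths are disjoint.

**Pins and cells.** The pins are the pairs $(\xi,m)$ with $\xi$ a vertex of a tree on level $m$. A station at $\zeta$ contributes a cell $(\zeta,w)$ for each vertex $w$ of its graph. A tree edge from $\xi$ to $\xi+2e$ on level $m$ contributes the two cells (1).

### Step 3. The solutions of this problem

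First we exclude unintended contacts. The paths (e) starting in row 0 lie in the box $[0,7k+2]\times[0,2k]$ if $j=1$, and in $[0,3k]\times[0,6k+2]$ if $j=2$. This box contains rows $0$ and $e_j$.

Suppose the box meets its translate by $\lambda(n)$. Then the $j$-th coordinate of $\lambda(n)$ is at most $7k+2$ in absolute value, and the other is at most $3k$. The sum and difference of the coordinates are
$$(8k+2)(n_1+n_2)\quad\text{and}\quad(4k+2)(n_1-n_2).$$
Hence $|n_1+n_2|\le1$ and $|n_1-n_2|\le2$. Checking these cases leaves only $n=0,\pm e_j$.

It follows that these paths meet the rows only at their endpoints. They could meet their own translates only at endpoints, and $\tau\neq\tau'$ excludes that. Trees (a)–(d) stay within distance 3 of their row, and distinct rows are more than $k$ apart. So trees on the same level are disjoint, and no tree edge has its midpoint at a station.

Say that a pin $(\xi,m)$ *touches* a station if the station is at distance 1 from $\xi$ and $m$ is an edge of its graph. By parity, the direction to the station is then parallel to $m$. Each station is touched by at most one pin on each level. The stations touched are:

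* for (a) and (c), the two stations of the terminal;
* for (b), the stations $\{2,12\}$ and $\{0,4,10\}$, respectively;
* for (d), the chosen station;
* for (e), the two left stations and the two right stations, respectively.

Now consider a solution. Only rungs and private edges carry trees that have edges, and these levels are at least 5 apart. So at a position that is not a station, the only available dominoes are those contributed by single tree edges. Hence each pin points either along an edge of its own tree or to a station that it touches.

Every tree edge must be chosen exactly once. A tree has one more vertex than it has edges, so exactly one of its pins points to a station. Each choice of that pin extends uniquely, since all other pins of the tree must point towards it. At each station, the dominoes laid form a perfect matching.

Solutions therefore correspond bijectively to choices of a perfect matching at every station such that:

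1. for each tree on level $m$, exactly one station touched by it uses $m$;
2. a station uses $m$ only if it is touched on level $m$.

Trees (a) and (c) say that the two stations of each terminal have opposite states. Thus the states are as in the table, for some bits $x,y,z$. The two trees (b) then say
$$(1-x-z)+(1-y)=1\quad\text{and}\quad x+z+y=1,$$
and both are the gate equation. Trees (d) impose the constants. Each path (e) imposes its link. Condition 2 concerns only the untouched stations in (d), where it now holds automatically.

So the solution space is conjugate to $X$, with $n$ acting by translation through $\lambda(n)$.

### Step 4. Projection to the plane

Let $\rho(x,y)=(x+y,x-y)$. Choose distinct large primes $h_1,h_2\equiv1\pmod4$, and put
$$\varphi(\xi,m)=\tfrac12\bigl(\operatorname{diag}(h_1,h_2)\rho\xi+\rho m\bigr).$$
All pins, cells and points (1) satisfy $\xi\equiv m\pmod 2$, so their images lie in $\Delta$. Their levels are bounded. Hence, for large $h_1,h_2$, the map $\varphi$ is injective on these points, and the pins do not map onto $\Delta$.

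The vectors $\rho e$ are the four vectors $\varepsilon(1,1)$ with $\varepsilon\in K$. So (1) maps to $\varphi(\xi,m)+\varepsilon P$, where
$$P=\{\tfrac12(h_1+1,h_2+1),\ \tfrac12(h_1-1,h_2-1)\}.$$
Translation by $\lambda(n)$ becomes translation by $\operatorname{diag}(u,v)\rho n$, where $u=h_1(4k+1)$ and $v=h_2(2k+1)$. These numbers are odd and coprime. This proves Proposition 4. ∎

We next add pins that have no freedom of choice.

**Lemma 5.** *One can compute a pinned system $(P,\Pi,R)$ of period $(p,q)$, with $u\mid p$ and $v\mid q$, whose solution space is conjugate to $X$ and which satisfies:*

* **(P1)** *The map $\Pi/\Delta(p,q)\to\Delta/\Delta(u,v)$ is bijective.*
* **(P2)** *The four sets $\varepsilon\Pi$, $\varepsilon\in K$, are disjoint. The image of their union in $\mathbb Z/p\times\mathbb Z/q$ is invariant under no nonzero translation.*
* **(P3)** *$|P|=2$, and $KP$ consists of eight points that are distinct modulo $\Delta(p,q)$.*

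*Proof.* Take distinct primes $u',v'>2uv+2$, and put $p=uu'$ and $q=vv'$. Then
$$\Delta/\Delta(p,q)=(\mathbb Z/u\times\mathbb Z/v)\times(\mathbb Z/u'\times\mathbb Z/v').$$
Call the second component of a point its *floor*.

Multiply the system of Proposition 4 by $\operatorname{diag}(u',v')$, and translate its pins and cells to floor $(1,1)$. Property (P3) holds. The new $P$ lies on floor $(0,0)$, so different floors do not interact.

The classes of pins have distinct first components, and at least one first component is missing. For each missing one, add a class of pins $c+\Delta(p,q)$ with that first component, together with the cells $c+P+\Delta(p,q)$. Use the floors $(2,1),(3,1),\dots$ in turn. By (P3), the only solution on such a floor is $\sigma\equiv1$. So the solution space is unchanged, and (P1) holds.

The four sets $\varepsilon\Pi$ occupy disjoint sets of floors, and none of these floors has a zero coordinate. Since $u',v'$ are prime, a translation preserving the union must have floor $(0,0)$. It then fixes the unique class on floor $(2,1)$, so it is zero. ∎

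## 3. From several tiling equations to one polyomino

Let $\mathcal C,\mathcal H,\mathcal V\subset\mathbb Z^2$ be the sets of points of parity (odd, odd), (odd, even) and (even, odd), respectively.

A *layout* consists of sets of *pivots* $A\subset\mathcal H$ and $B\subset\mathcal V$, with a map $\sigma:A\cup B\to K$. A *test* is a pair $(F,F')$ of finite subsets of $\mathcal V$. The layout *passes* the test if each of the following two families partitions $\mathcal C$, with empty members ignored:
$$\begin{aligned}
&\text{(I)}&& a+\sigma(a)F\ \ (a\in A),&& b+s\sigma(b)F'\ \ (b\in B);\\
&\text{(II)}&& a+\sigma(a)F'\ \ (a\in A),&& b+s\sigma(b)F\ \ (b\in B).
\end{aligned}$$
The *placements* of the layout at scale $n$ are the isometries $x\mapsto na+\sigma(a)x$ and $x\mapsto nb+s\sigma(b)x$.

**Lemma 6.** *Let $(F_0,F_0),(F_1,F_1'),\dots,(F_r,F_r')$ be tests, with $F_0$ nonempty and $K$-invariant. One can compute a polyomino $T$ and a scale $n$ such that:*

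1. *The images of $T$ under the placements of a layout tile the plane if and only if the layout passes all the tests.*
2. *Take any tiling by $T$, and choose an isometry from $T$ onto each tile. After moving the tiling by an isometry, the chosen isometries are the placements of a layout. For a tiling in $\Omega(T)$, an integer translation suffices. No motion is needed if one chosen isometry already has the form of a placement.*

*Proof.* Take $n$ large. Inside the open triangle $0<y<x<n$, choose pairwise disjoint polyominoes $H,Q_1,\dots,Q_r$, where $H$ is an L-tetromino and each $Q_j$ is a $3\times3$ square. Note that $H$ has no nontrivial symmetry.

The *body* is $[-n,n]^2$ with the interiors of all $D$-images of these shapes removed. Let $J$ be the union of the body and the eight *satellites* $g(H+2ne_1)$, $g\in D$. Then $J$ is $D$-invariant, and the sets
$$nc+J,\qquad nc+KQ_j,\qquad nc+sKQ_j\qquad(c\in\mathcal C,\ 1\le j\le r) \tag{2}$$
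tile the plane. Define
$$T=(nF_0+J)\ \cup\ \bigcup_{j=1}^r\bigl((nF_j+KQ_j)\cup(nF_j'+sKQ_j)\bigr).$$

A placement maps $T$ to a union of sets (2). Each set $nc+J$ is used exactly once if and only if test 0 is passed. Each set $nc+KQ_j$ is used exactly once if and only if (I) holds for test $j$. The sets $nc+sKQ_j$ give (II) in the same way. This proves part 1.

For part 2, cut every tile into its *pieces*: bodies, satellites and $3\times3$ squares. Every piece has connected interior. Satellites have area 4, and all other pieces are larger.

Call a copy of $J$ *aligned* if it is positioned by a map $x\mapsto gx+nc$ with $g\in D$ and $c\in\mathcal C$. Move the tiling so that one copy is aligned. In the two special cases of the statement, this needs only an integer translation, or no motion.

Consider the hole $nc+gH$ in an aligned copy. Its boundary lies in the body. So a piece meeting the interior of the hole lies inside the hole. By area, this piece is a satellite and equals the hole. Write it as $\gamma g'(H+2ne_1)$, where $\gamma J$ is the copy of $J$ to which it belongs. Since $H$ has no symmetry,
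$$\gamma g'(x)=gx+n(c-2ge_1).$$
Thus the tiling contains an aligned copy centred at $n(c-2ge_1)$.

By induction there is an aligned copy at every point of $n\mathcal C$. No room remains for another body, so all copies of $J$ are aligned.

Hence every chosen isometry has the form $x\mapsto gx+n(c-gf)$, with $c\in\mathcal C$ and $f\in F_0$. The pivot $c-gf$ lies in $\mathcal H$ if $g\in K$, and in $\mathcal V$ if $g\in sK$. Two tiles with the same pivot would overlap, because $F_0$ is $K$-invariant. So the chosen isometries are the placements of a layout. ∎

## 4. The tests

### The intended pivots

Fix the system of Lemma 5. Put
$$N=pq,\qquad \iota=8\operatorname{diag}(q,p),\qquad \Lambda=\iota\Delta(p,q)=8N\Delta,\qquad G=\mathbb Z^2/\Lambda,$$
$$o=(N,2N),\qquad O=Ko,\qquad t=(8N,0).$$
We regard $\Lambda$-invariant sets as subsets of $G$. The symbol $\oplus$ denotes a sum in $G$ in which representations are unique. In $G$, the element $t$ has order 2 and is fixed by $D$.

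Define the following sets, all invariant under $K$ and $\Lambda$:
$$A_0=K(o+\iota\Pi),\qquad B_0=sA_0+t,\qquad R_0=K(o+\iota R),$$
$$E=sO+8\Delta(u,v),\qquad E^+=E\sqcup(E+t).$$
Then $A_0\subset\mathcal H$ and $B_0,E^+\subset\mathcal V$. Since $\iota\Delta\subset8\Delta(v,u)$, both $A_0$ and $R_0$ lie in $sE=O+8\Delta(v,u)$.

We have $O+sO=N\{\pm1,\pm3\}^2$, and $N$ is odd. So the 32 sums in $O+sO+\{0,t\}$ represent each class of $\mathcal C$ modulo $8\Delta$ exactly once. Putting $Y=O+sO+8\Delta$, we get
$$\mathcal C=Y\sqcup(Y+t),\qquad sY=Y.$$

Now $q$ is a unit modulo $u$, and $p$ is a unit modulo $v$. So (P1) gives $\varepsilon\iota\Pi\oplus8\Delta(u,v)=8\Delta$ for each $\varepsilon\in K$. Consequently
$$A_0\oplus E=Y=sA_0\oplus sE,\qquad B_0\oplus sE=Y+t, \tag{3}$$
$$A_0\oplus E^+=\mathcal C=B_0\oplus sE^+. \tag{4}$$

### Sections

The group $K$ acts freely on $E^+/\Lambda$, because the four points of $sO$ are distinct modulo 8. So every subset $Z\subset E^+$ invariant under $K$ and $\Lambda$ has a *section*, meaning a finite $K$-invariant set of representatives modulo $\Lambda$. One representative in each $K$-orbit of classes may be chosen freely. We write $[Z]$ for a fixed section.

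For distinct $f,f'\in[E^+]$ and $\lambda\in\{8N(\pm1,\pm1)\}$, there is a section $F$ of $E^+$ with
$$f-f'+\lambda\in F-F. \tag{5}$$
To see this, choose $h\in8\Delta(u,v)$ with $2h_i\not\equiv-f_i-f_i'\pmod N$ for $i=1,2$. This is possible because $N$ is odd and $N/u,N/v>1$. Then $f+h$ and $f'+h$ lie in different $K$-orbits of $E^+/\Lambda$. So some section contains both $f+h+\lambda$ and $f'+h$.

Let $\mathcal F$ consist of $[E^+]$ and one such section for each triple $(f,f',\lambda)$. Put $S=[sA_0]$. Our tests are:

* **(T0)** $([E],[E])$;
* **(T1)** $(F,\varnothing)$, for each $F\in\mathcal F$;
* **(T2)** $\bigl(S,\ [E^+\setminus B_0]\bigr)$;
* **(T3)** $\bigl(S+\iota P,\ [E^+\setminus(sR_0+t)]\bigr)$.

All these sets except $S+\iota P$ are $K$-invariant. So only (T3) involves $\sigma$.

### The pivots are forced

**Lemma 7.** *A layout passes (T0)–(T2) if and only if $(A,B)=(A_0+d,B_0+d)$ for some $d\in2\mathbb Z^2$. The only translations preserving both $A_0$ and $B_0$ are those in $\Lambda$.*

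*Proof.* The pair $(A_0,B_0)$ passes (T0) by (3), and (T1) by (4). It passes (T2) by (4) and the identities
$$A_0\oplus sA_0=B_0\oplus sB_0,\qquad A_0\oplus B_0=B_0\oplus A_0,$$
which give (I) and (II), respectively. Translation by $2\mathbb Z^2$ preserves all tests.

Conversely, suppose that a layout passes (T1) and (T2).

*Periodicity.* Fix $a\in A$, $f\in[E^+]$ and $\lambda\in\{8N(\pm1,\pm1)\}$. By (T1),
$$a+\lambda+f=a'+f'$$
for some $a'\in A$ and $f'\in[E^+]$. If $f'\ne f$, then $a'\ne a$, and (5) makes $a+F$ and $a'+F$ overlap for some $F\in\mathcal F$. So $f'=f$ and $a+\lambda\in A$. Thus $A$ is $\Lambda$-invariant. The same argument applies to $sB$.

From now on we work in $G$. Comparing (T1) with (4) gives $|A|=|B|=|A_0|=:\nu$. Put $B'=B+t$. Comparing part (II) of (T1) with part (I) of (T2) gives
$$Z:=A\oplus sA_0=B'\oplus A_0,\qquad |Z|=\nu^2. \tag{6}$$

*Product structure.* Let $W=\mathbb Z/p\times\mathbb Z/q$, and let $\pi:G\to W$ be reduction of coordinates. Define
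$$\theta:G\to W\times W,\qquad\theta(z)=(\pi z,\pi sz).$$
The map $\pi s$ vanishes on $A_0$. Also $\pi o=0$, and $\iota$ induces an automorphism of $W$. So by (P2), $\pi$ is injective on $A_0$, and $U=\pi A_0$ is invariant under no nonzero translation. For $a\in A$ and $b\in B'$ we have
$$\theta(b+A_0)=(\pi b+U)\times\{\pi sb\},\qquad \theta(a+sA_0)=\{\pi a\}\times(\pi sa+U). \tag{7}$$

By (6) and (7), every nonempty row and every nonempty column of $\theta(Z)$ has at least $\nu$ points. In particular there are at least $\nu$ nonempty rows and at least $\nu$ nonempty columns. But $|Z|=\nu^2$. Therefore $\theta$ is injective on $Z$, and $\theta(Z)=U_1\times U_2$ with $|U_1|=|U_2|=\nu$.

It follows that $\pi b+U=U_1$ for every $b\in B'$, so $\pi b$ does not depend on $b$. Likewise $\pi sa$ does not depend on $a\in A$.

*Conclusion.* For any $a\in A$ and $b\in B'$, the row and the column in (7) meet. Since $\theta$ is injective on $Z$, there are $c,c'\in A_0$ with $a+sc'=b+c$. Applying $\pi$ and $\pi s$ gives
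$$\pi c=\pi a-\pi b,\qquad \pi c'=\pi sb-\pi sa.$$
So $c$ depends only on $a$, and $c'$ only on $b$. Hence $a-c=b-sc'$ is a constant $d$. By cardinality, $A=A_0+d$ and $B=B_0+d$. By parity, $d\in2\mathbb Z^2$.

Finally, let $d$ preserve $A_0$ and $B_0$. Since $\pi s$ vanishes on $A_0$ and $\pi$ vanishes on $B_0$, we have $\theta(d)=0$. Injectivity of $\theta$ on $A_0$ gives $d=0$ in $G$. ∎

### The orientations solve the pinned system

For a layout with pivots $(A_0,B_0)$, define eight maps $\sigma_g:\Pi\to K$, $g\in D$, by
$$\sigma_\varepsilon(c)=\varepsilon\,\sigma\bigl(\varepsilon(o+\iota c)\bigr),\qquad
\sigma_{s\varepsilon}(c)=\varepsilon\,\sigma\bigl(t+s\varepsilon(o+\iota c)\bigr)\qquad(\varepsilon\in K).$$
Giving $\sigma$ is the same as giving these eight maps. Translation by $\lambda\in\Lambda$ shifts $\sigma_g$ by $\iota^{-1}g^{-1}\lambda$.

**Lemma 8.** *Such a layout passes (T3) if and only if every $\sigma_g$ solves the pinned system.*

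*Proof.* Consider (I). By (4), the sets indexed by $B_0$ are disjoint, and their union is the complement in $\mathcal C$ of
$$B_0+R_0+t=R_0+S.$$
So (I) says that the sets $a+\sigma(a)\iota P+S$, for $a\in A_0$, partition $R_0+S$.

By (3), the translates $y+S$ with $y\in sE$ are pairwise disjoint. The set $R_0$ and all the sets $a+\sigma(a)\iota P$ lie in $sE$. We may therefore cancel $S$: condition (I) holds if and only if the sets $a+\sigma(a)\iota P$ partition $R_0$.

This condition splits over the four disjoint cosets $\varepsilon o+\iota\Delta$. For $a=\varepsilon(o+\iota c)$ we have
$$a+\sigma(a)\iota P=\varepsilon\bigl(o+\iota(c+\sigma_\varepsilon(c)P)\bigr).$$
So (I) says exactly that the four maps $\sigma_\varepsilon$ are solutions.

The map $z\mapsto s(z-t)$ preserves $\mathcal C$ and exchanges $A_0$ with $B_0$. It turns (II) into (I), with $\sigma_{s\varepsilon}$ in place of $\sigma_\varepsilon$. ∎

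### Proof of Theorem 1

Apply Lemma 6 to (T0)–(T3), obtaining $T$ and $n$. All choices made are effective. Put $L=n\Lambda$. Let $\Omega_0$ be the set of tilings given by layouts that have pivots $(A_0,B_0)$ and pass all tests.

By Lemmas 6 and 7, every tiling by $T$ is congruent to one in $\Omega_0$, and every tiling in $\Omega(T)$ is an integer translate of one in $\Omega_0$. By Lemmas 5 and 8, the layouts defining $\Omega_0$ form a compact space homeomorphic to $X^D$, with the stated action. If $X$ is empty, we are done.

Otherwise, we claim that $T$ has no nontrivial symmetry. Suppose it had one. In a tiling from $\Omega_0$, compose a single placement with this symmetry. By Lemma 6, we obtain a second layout that passes all tests and differs from the first in exactly one placement. Both layouts have $\Lambda$-invariant pivot sets, so their pivots agree. By Lemma 8, two solutions of the pinned system then differ at exactly one pin. This is impossible, because the four sets $\varepsilon P$ are distinct.

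So each tile determines its placement. The continuous map from layouts onto $\Omega_0$ is therefore injective, and hence a homeomorphism.

Finally, if $\Omega_0$ meets $\Omega_0+d$, then $d$ preserves both $nA_0$ and $nB_0$. Lemma 7 gives $d\in L$. This proves (E1) and (E2), and projection to the identity coordinate of $X^D$ gives (E3). ∎

## 5. Sturmian lattices

Take a Sturmian lattice with gaps in $\{\kappa,\kappa+1\}$. Put $a_i=a(i+1)-a(i)-\kappa\in\{0,1\}$, and define $b_j,c_k$ likewise. Its *code* is the configuration
$$(j,k)\mapsto\bigl(a_{-j-k-1},\,b_j,\,c_k,\,\eta(j,k)\bigr),\qquad \eta(j,k)=a(-j-k)+b(j)+c(k)\in\{\pm\tfrac12\}.$$
The first three symbols are constant along antidiagonals, columns and rows, respectively. Moreover
$$\eta(j+1,k)-\eta(j,k)=b_j-a_{-j-k-1},\qquad \eta(j,k+1)-\eta(j,k)=c_k-a_{-j-k-1}.$$

Conversely, every configuration obeying these local rules is a code. To see this, choose $\kappa$ and sum the gaps, starting from $b(0)=c(0)=0$ and $a(0)=\eta(0,0)$. So the codes form an SFT. A code determines its lattice up to translation and the choice of $\kappa$.

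By [AHI, §3.3], each of the three gap words is 2-balanced: two factors of equal length have numbers of 1s differing by at most 2. The three words also share one frequency $\alpha$ of 1s, which is the slope. Hence the slope is the unique number with
$$\bigl||w|_1-\alpha|w|\bigr|\le2\quad\text{for every factor }w\text{ of }(b_j), \tag{8}$$
where $|w|_1$ counts the 1s in $w$. In particular, the slope depends continuously on the code.

Every $\alpha\in[0,1]$ occurs. Take the three sequences $i\mapsto i\kappa+\lfloor i\alpha+\rho_l\rfloor+\frac12$, where $\rho_0+\rho_1+\rho_2=0$ and no $\rho_l$ lies in $\mathbb Z+\alpha\mathbb Z$.

We write $\mathrm{SL}(\Sigma)$ for the set of codes with slope in $\Sigma$. We use the following known result.

**Simulation theorem** [AS, DRS]. *Let $\Xi\subset\{0,1\}^{\mathbb Z}$ be a subshift defined by a computably enumerable set of forbidden words. Then the set of configurations on $\mathbb Z^2$ that are constant on columns and have rows in $\Xi$ is a letter-to-letter image of an SFT.*

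### Proof of Theorem 2

*Sufficiency.* Let $\Sigma$ be effectively closed. For a finite word $w_0$, let $I(w_0)$ be the set of $\alpha\in[0,1]$ satisfying (8) for all factors of $w_0$. It is empty or a closed interval with computable rational endpoints.

Forbid $w_0$ when $I(w_0)\cap\Sigma=\varnothing$. By compactness, these words are computably enumerable. Again by compactness, the resulting subshift $\Xi$ consists of the sequences satisfying (8) for some $\alpha\in\Sigma$.

Superimpose the SFT from the simulation theorem on the SFT of codes, and require that its output letter at $(j,k)$ equal $b_j$. This gives an SFT that factors onto $\mathrm{SL}(\Sigma)$. Every SFT is conjugate to a Wang shift by higher-block recoding. Theorem 1 now gives a polyomino that enforces $\mathrm{SL}(\Sigma)$.

*Necessity.* Let $T$ enforce $\mathrm{SL}(\Sigma)$. By (E2), $\Omega_0$ is clopen in $\Omega(T)$, so it is an SFT for the action of $L$. The map in (E3) is given by a local rule. The set $\Sigma$ is a continuous image of $\Omega_0$, so it is closed.

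Let $I$ be a closed rational interval. It misses $\Sigma$ exactly when every point of $\Omega_0$ has an image whose word $(b_j)$ contains a factor $w_0$ with $I(w_0)\cap I=\varnothing$. By compactness, when this holds it can be verified by inspecting all locally admissible patterns on some finite square. So these intervals can be enumerated. Their interiors cover the complement of $\Sigma$.

*Aperiodicity.* A singleton $\{\alpha\}\subset[0,1]$ is effectively closed exactly when $\alpha$ is computable. Let $\alpha$ be computable and irrational, and let $T$ enforce $\mathrm{SL}(\{\alpha\})$. This set is nonempty, so $T$ tiles the plane.

A period of a tiling in $\Omega_0$ is an integer vector, and it lies in $L$ by (E2). It therefore gives a period $(j,k)$ of the code. The words $b$ and $c$ are then invariant under shifts by $j$ and $k$, respectively. Since their frequency is irrational, $j=k=0$. By (E1) and (E2), no tiling by $T$ has a nonzero period. ∎

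## 6. A connected tile

**Proposition 9.** *For every polyomino $T$ there is a connected tile $T'$, a finite union of polygons, with the following property. Up to congruence, the tilings by $T'$ are exactly those obtained from tilings in $\Omega(T)$ by replacing each grid square by a translate of one fixed shape.*

*Proof.* Centre a grid square $Q$ at the origin, and let $\Gamma=\mathbb Z^2\rtimes D$. For every nonzero $v\in\mathbb Z^2$ with $|v|\le\operatorname{diam}T$, choose a segment from the interior of $Q$ to the interior of $Q+v$. Choose them generically, so that any two of their $\Gamma$-images share at most one point.

Cut all the images at their common points. These include all crossings with grid lines, since grid lines are mirrors of $\Gamma$. The group $\Gamma$ permutes the resulting subsegments freely, and those on the chosen segments represent each orbit once.

Thicken the subsegments $\Gamma$-equivariantly into thin convex quadrilaterals having them as diagonals. Make the quadrilaterals so thin that they meet one another, and the grid lines, only at the ends of these diagonals.

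The *body* is $Q$ minus the interiors of all quadrilaterals. It is connected, because a path in $Q$ can be diverted along their boundaries. Let $J$ be the union of the body and the $D$-images of the quadrilaterals along the chosen segments. Then $J$ is connected and $D$-invariant, its integer translates tile the plane, and it meets $J+v$ for every $v$ above. Hence the union $T'$ of the sets $J+c$, over the centres $c$ of the squares of $T$, is connected.

The *pieces* of $J$ are its quadrilaterals and the closures of the components of the interior of its body. Choose one quadrilateral $H$ of $J$ lying in $Q+e_1$. Narrowing its orbit, we may assume that $H$ has no nontrivial symmetry, and that it has smaller area than every piece other than its $D$-images.

The argument of Lemma 6 now applies. In a tiling by $T'$, move one copy of $J$ to its standard position. Each hole $g(H-e_1)$ of its body must be filled by a copy of $H$, and this forces the copy $J-ge_1$. By induction, the copies of $J$ are exactly its integer translates, each positioned by an element of $\Gamma$. So the tiling comes from one in $\Omega(T)$. The converse is immediate. ∎
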